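\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp convergence for weakly driven lattice gases]{Sharp convergence to the steady state for weakly driven lattice gases in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study exclusion processes on a $d$-dimensional slab of width $n$, coupled to reservoirs with arbitrary densities in $(0,1)$. The exchange rates are any finite-range perturbation of order $1/n$ of the symmetric ones. We assume no reversibility, monotonicity or gradient condition, and the steady state is not explicit. We prove that at time $\frac{d}{2\lambda}\log n+\frac b\lambda$ the total variation distance to the steady state converges to $\|\mc N(\gamma e^{-b},1)-\mc N(0,1)\|_{\TV}$. This holds for every initial law with a density profile and for the worst initial configuration. The constants $\lambda$ and $\gamma$ are given by fluctuating hydrodynamics. We also show that the steady state has Gaussian density fluctuations in every dimension.
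\end{abstract}

\maketitle

\section{Introduction}

Many large Markov chains stay far from their stationary law for a long time and then reach it within a much shorter window. This is the \emph{cut-off phenomenon} \cite{AD}. Its most precise form describes the total variation distance inside the window by a limit function, the \emph{cut-off profile}. For a diffusive particle system one expects the profile to be decided at the macroscopic level. The slowest mode of the hydrodynamic equation decays until it has the size of the stationary fluctuations, and what remains is the problem of telling apart two shifted Gaussian laws. The difficulty is to prove that no other function of the microscopic configuration remembers the initial state.

For the symmetric simple exclusion process (SSEP) this picture is well established. Lacoin \cite{Lac} found the profile on the circle, and Chen \cite{Chen2} on tori of higher dimension; see \cite{HKS} for cut-off on more general graphs. Mixing with open boundaries was studied in \cite{GNS}. Gon\c calves, Jara, Marinho and Menezes \cite{GJMM} obtained the profile on the segment with two equal reservoirs, starting from product measures with a smooth density. Salez \cite{Sal} characterized cut-off on arbitrary networks with equal reservoirs. For unequal reservoirs, Tran \cite{Tran} proved cut-off on the segment, Schulman and Sinclair \cite{SS} bounded the mixing time on general graphs, and profiles were announced in \cite{Chen1}. In all of these symmetric models the mean density solves a closed linear equation. For a nonlinear model, the weakly asymmetric exclusion process (WASEP), Labb\'e and Lacoin \cite{LL} proved cut-off on a closed segment, where the chain is reversible and monotone.

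The systems studied in macroscopic fluctuation theory \cite{MFT} are driven by reservoirs and by weak external fields. In general their hydrodynamic equation is nonlinear, and their steady state is unknown and has long-range correlations \cite{Spohn}. We treat a whole class of such systems: all finite-range perturbations of order $1/n$ of the SSEP exchange rates, with no bound on the prefactor, in every dimension. Let $d_n(t;\nu^n)$ be the distance to the steady state at diffusive time $t$, for an initial law $\nu^n$ with density profile $u_0$. We prove that
\begin{equation}\label{intro}
\lim_{n\to\infty}d_n\big(\tfrac d{2\lambda}\log n+\tfrac b\lambda;\nu^n\big)=\mc G\big(\gamma(u_0)e^{-b}\big),\qquad \mc G(a):=\|\mc N(a,1)-\mc N(0,1)\|_{\TV}.
\end{equation}
Here $\lambda$ is the principal decay rate of the hydrodynamic equation, linearized at its stationary solution. The constant $\gamma(u_0)$ is the amplitude of the principal mode, measured in the Cameron--Martin norm of the stationary fluctuation field. The central limit theorem for that field is part of our result. It was known in dimension one for the SSEP \cite{LMO} and the WASEP \cite{DELO}; see \cite{GLM,JM,LS} for fluctuations around time-dependent profiles in dimensions $d\le3$.

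The proof in \cite{GJMM} uses Yau's relative entropy method to replace the law of the process by a product measure, up to a vanishing error. Long-range correlations rule out such a replacement in general. Our argument never approximates the law. We show instead that, up to a small error, \emph{a change of the initial configuration has the same effect on every observable as an external field applied later}. An external field changes the law of the path by an explicit Girsanov density, and \eqref{intro} follows by choosing the cheapest field.

Trading a variation of the initial point for a variation of the noise is the idea behind the formulas of Bismut and Elworthy--Li \cite{Bis,EL}. Doing so up to a small remainder, which is then iterated away, is due to Hairer and Mattingly \cite{HM}. Those works concern diffusions, which have a Jacobian. Our substitute is a \emph{tangent process}, made of weights carried by the particles. The weights are not close to the solution of the linearized equation site by site, but they are close in $H^{-1}$. This suffices because the derivatives of any evolved observable, restricted to the occupied sites, extend to a function in $H^1$. We also use a computation in the style of Bakry and \'Emery \cite{BE}, and the classical comparison with the stirring process over short times \cite{DP}.

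Section \ref{s2} defines the model and states the results. In Section \ref{s3} we derive \eqref{intro} from a linear response estimate and a Gaussian computation. The tangent process is built in Section \ref{s4}, and the linear response estimate is proved in Section \ref{s5}. Section \ref{s6} contains the Gaussian computation. Facts about the hydrodynamic equation are gathered in the appendix.

\section{Notation and main results}\label{s2}

Fix $d\ge1$. Let $\bb D:=(0,1)\times\bb T^{d-1}$, $\Lambda_n:=\{1,\dots,n-1\}\times(\bb Z/n\bb Z)^{d-1}$ and $\Omega_n:=\{0,1\}^{\Lambda_n}$. The boundary $\partial\Lambda_n$ consists of the sites with $x_1\in\{1,n-1\}$. An \emph{edge} is a pair $e=(x,y)$ of sites of $\Lambda_n$ with $y=x+\mathbf e_i$, and the letters $x,y,i$ keep this meaning whenever $e$ is present. The configuration $\eta^e$ is obtained from $\eta$ by exchanging $\eta_x$ and $\eta_y$, and $\eta^z$ by flipping $\eta_z$. For $f:\Omega_n\to\bb R$ put
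\[
\nabla_ef(\eta):=f(\eta^e)-f(\eta),\qquad D_zf(\eta):=(1-2\eta_z)\big(f(\eta^z)-f(\eta)\big).
\]
Thus $D_zf$ is the effect of a particle at $z$, and it does not depend on $\eta_z$. We write $\la\cdot,\cdot\ra$ and $|\cdot|$ for the Euclidean product and norm of $\bb R^{\Lambda_n}$, and
\[
Df:=(D_zf)_{z\in\Lambda_n},\qquad \|f\|_*:=\max_\eta|Df(\eta)|.
\]

The model is specified by a smooth reservoir density $\rho:\partial\bb D\to(0,1)$ and by real functions $g_i(v,\xi)$, $1\le i\le d$. These are smooth in $v\in\overline{\bb D}$ and depend on finitely many coordinates of $\xi\in\{0,1\}^{\bb Z^d}$. Let $g_e(\eta):=g_i(x/n,\tau_x\eta)$, where $\tau_x$ is the shift and the sites outside $\Lambda_n$ are declared all empty or all occupied. We consider the chain $\{\eta_t;t\ge0\}$ generated by
\[
Lf:=n^2\sum_ec_e\nabla_ef+n^2\sum_{z\in\partial\Lambda_n}(\rho_z-\eta_z)D_zf,\qquad c_e:=1+\frac{g_e}n,
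\]
where $\rho_z$ is the value of $\rho$ at the point of $\partial\bb D$ nearest to $z/n$. For large $n$ the chain is irreducible. We denote its semigroup by $P_t$ and its invariant measure by $\mu^n$, and we set $d_n(t;\nu):=\|\nu P_t-\mu^n\|_{\TV}$.

Let $\nu_r$ be the Bernoulli product measure of density $r$, and let $\chi(r):=r(1-r)$. The hydrodynamic equation is
\begin{equation}\label{hydro}
\partial_tu=\Delta u-\dv F(v,u),\quad u|_{\partial\bb D}=\rho,\qquad F_i(v,r):=\nu_r\big[g_i(v,\xi)(\xi_0-\xi_{\mathbf e_i})\big].
\end{equation}
For instance, $g_i=\frac12E_i(v)(\xi_0-\xi_{\mathbf e_i})$ gives the WASEP in an arbitrary field $E$, with $F=\chi E$. We write $F'$ for $\partial_rF$.

A \emph{profile} is a measurable function $u_0:\bb D\to[0,1]$. We identify a vector of $\bb R^{\Lambda_n}$ with the step function that takes its $z$-th value on $z/n+[0,1/n)^d$ and vanishes on the rest of $\bb D$. In particular, configurations are profiles. A sequence $\nu^n$ is \emph{associated with} $u_0$ if $\int\eta\phi\to\int u_0\phi$ in $\nu^n$-probability for each $\phi\in C(\overline{\bb D})$.

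By Lemma \ref{A2}, equation \eqref{hydro} has a unique stationary profile $\bar u$. The operator
\[
Am:=\Delta m-\dv\big(F'(v,\bar u)m\big),\qquad m|_{\partial\bb D}=0,
\]
has a simple principal eigenvalue $-\lambda<0$ with eigenfunction $h>0$. For each initial profile there is a number $c(u_0)$ such that $e^{\lambda t}(u_t-\bar u)\to c(u_0)h$. Fluctuating hydrodynamics predicts the stationary covariance
\[
\mc C(\phi):=2\int_0^\infty\!\!\int_{\bb D}\chi(\bar u)\,|\nabla e^{tA^*}\phi|^2\,dv\,dt .
\]
Define
\[
\|h\|_{\mc C}:=\sup_{\phi\in L^2\setminus\{0\}}\frac{\int h\phi}{\sqrt{\mc C(\phi)}},\qquad \gamma(u_0):=|c(u_0)|\,\|h\|_{\mc C},\qquad t^n(b):=\frac d{2\lambda}\log n+\frac b\lambda .
\]
The norm $\|h\|_{\mc C}$ is positive and finite by Lemma \ref{A3}.

\begin{theorem}\label{t1}
Let $\nu^n$ be any sequence of probability measures associated with a profile $u_0$. For each $b\in\bb R$,
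\[
\lim_{n\to\infty}d_n(t^n(b);\nu^n)=\mc G(\gamma(u_0)e^{-b}).
\]
Moreover, $\gamma_*:=\max\{\gamma(\mathbf 0),\gamma(\mathbf 1)\}$ is positive and
\[
\lim_{n\to\infty}\max_{\eta\in\Omega_n}d_n(t^n(b);\delta_\eta)=\mc G(\gamma_*e^{-b}).
\]
\end{theorem}

The proof gives two further results.

\begin{theorem}\label{t2}
For every $\phi\in C(\overline{\bb D})$, the law under $\mu^n$ of
\[
Y(\phi):=n^{-d/2}\sum_z\phi(z/n)\big(\eta_z-\mu^n(\eta_z)\big)
\]
converges to $\mc N(0,\mc C(\phi))$.
\end{theorem}

\begin{theorem}\label{t3}
For every $s>0$ and $\eps>0$ there is a constant $C$ such that, for all large $n$, all $f$ and all $t\ge0$,
\[
\|P_sf\|_*\le C\|f\|_\infty,\qquad \|P_tf\|_*\le Ce^{-(\lambda-\eps)t}\|f\|_* .
\]
\end{theorem}

\begin{remark}
For $d=1$, $g=0$ and constant $\rho$ we have $\lambda=\pi^2$ and $\mc C(\phi)=\chi(\rho)\int\phi^2$. Theorem \ref{t1} then gives the theorem of \cite{GJMM} when the first Fourier coefficient of $u_0-\rho$ is nonzero. If $c(u_0)=0$, we only show that mixing occurs before the window $t^n(b)$, whereas \cite{GJMM} locates the earlier window in its setting. Perturbations of the rates of order one, which change the diffusion coefficient, are not covered here.
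\end{remark}

\section{Proof of Theorem \ref{t1}}\label{s3}

A \emph{control} is a smooth vector field $\vt$ on $\bb R\times\overline{\bb D}$ with compact support in time. Put $\vt_e:=\vt_i(t,x/n)$. \emph{Adding the field} $\vt$ means replacing $g_e$ by $g_e+\frac12\vt_e(\eta_x-\eta_y)$, which adds $\chi\vt$ to the flux $F$. For this reason, in Theorem \ref{t4} and in Sections \ref{s4} and \ref{s5} we let $g$ depend smoothly on time. Constants depend on $g$ only through its range and through bounds on it and on its derivatives.

Given $f$ and a final time $T$, write $f_t(\xi):=\E[f(\eta_T)\,|\,\eta_t=\xi]$ and $P_Tf:=f_0$. The derivative of $P_Tf(\eta)$ in the direction of the field $n^{-d/2}\vt$ is
\[
\dot P_T^\vt f(\eta):=\int_0^T\E_\eta\big[L^\vt f_t(\eta_t)\big]dt,\qquad L^\vt:=\tfrac12n^{1-d/2}\sum_e\vt_e(\eta_x-\eta_y)\nabla_e .
\]
Let $\Gamma f:=Lf^2-2fLf$. Cauchy--Schwarz gives $|L^\vt f|\le C\|\vt\|_\infty(\Gamma f)^{1/2}$. Hence, if $\vt$ is supported in a time interval of bounded length starting at $s$,
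\begin{equation}\label{CR}
|\dot P^\vt_Tf(\eta)|\le C\|\vt\|_\infty\,\E_\eta\big[\Var(f(\eta_T)\,|\,\eta_s)\big]^{1/2}.
\end{equation}

Given $\eta\in\Omega_n$, $M_0\in\bb R^{\Lambda_n}$ and a control $\vt$, let $u$ solve \eqref{hydro} with $u_0=\eta$, and let $m$ solve
\begin{equation}\label{lin}
\partial_tm=\Delta m-\dv\big(F'(v,u)m+\chi(u)\vt\big),\qquad m|_{\partial\bb D}=0,\qquad m_0=n^{d/2}M_0 .
\end{equation}
Note that $\|m_0\|_2=|M_0|$. Our main estimate says that two perturbations which cancel in \eqref{lin} also cancel for the particle system, whatever the observable. It is proved in Section \ref{s5}.

\begin{theorem}[Linear response]\label{t4}
There are $\kappa,\eps_0>0$ with the following property. For each $t_*\in(0,1]$ there is $C$ such that, for all large $n$, all $0\le T\le\eps_0\log n$, all $\eta,M_0,f$, and all controls $\vt$ supported in $[0,T]$,
\begin{multline*}
\big|\la M_0,DP_{T+t_*}f(\eta)\ra+\dot P^\vt_{T+t_*}f(\eta)\big|\\
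\le C\|m_T\|_2\min\{\|f\|_\infty,\|f\|_*\}+Cn^{-\kappa}\big(|M_0|+\|\vt\|_{C^1}\big)\|f\|_* .
\end{multline*}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t3}]
Take $\vt=0$ and $T=0$, and maximize over $\eta$ and $|M_0|=1$. This gives
\[
\|P_{t_*}f\|_*\le C\|f\|_\infty+Cn^{-\kappa}\|f\|_*.
\]
Iterate $j=\lceil d/\kappa\rceil$ times with $t_*=s/j$ (we may assume $s\le1$), and use $\|f\|_*\le2n^{d/2}\|f\|_\infty$. This proves the first bound.

Next take $t_*=1$. By Lemma \ref{A2}, $\|P_{T+1}f\|_*\le C(e^{-\lambda T}+n^{-\kappa})\|f\|_*$. For $T$ large and fixed, and $n$ large, the factor is at most $e^{-(\lambda-\eps)(T+1)}$. Iterate, and use Lemma \ref{energy} on the remaining bounded time interval.
\end{proof}

We say that a control supported in $(-T_0,0)$ \emph{creates} $h$ if the solution of
\[
\partial_tm=Am-\dv(\chi(\bar u)\vt),\qquad m_{-T_0}=0,
\]
satisfies $m_0=h$. Its cost is $I(\vt):=\frac12\iint\chi(\bar u)|\vt|^2$. Fix such a control, $t_*\in(0,1]$ and $b\in\bb R$. The shifted control $\vt^r_t:=e^{-\lambda r}\vt_{t-r}$ produces $e^{-\lambda r}h$ at time $r$. Put $t^n:=t^n(b)$ and $r^n:=t^n-2t_*$, so that
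\[
e^{-\lambda r^n}=n^{-d/2}e^{-b+2\lambda t_*}.
\]
Let $Q^\alpha$ be the transition kernel over $[0,t^n]$ of the chain with the added field $\alpha\vt^{r^n}$. Then $Q^0=P_{t^n}$. By \eqref{CR}, for bounded $\alpha$,
\begin{equation}\label{lipa}
|\partial_\alpha Q^\alpha f|\le C\|f\|_\infty .
\end{equation}

\begin{proposition}\label{p1}
$\displaystyle\lim_{n\to\infty}\max_\eta\big\|P_{t^n}(\eta,\cdot)-\mu^nQ^{c(\eta)}\big\|_{\TV}=0$.
\end{proposition}

\begin{proof}
Let $\|f\|_\infty\le1$, and let $c'$ be the derivative of $c$ from Lemma \ref{A2}.

\emph{Step 1.} We claim that, uniformly in $\xi\in\Omega_n$, in $f$, in $\|M\|_\infty\le1$ and in bounded $\alpha$,
\begin{equation}\label{claim}
\la M,DQ^\alpha f(\xi)\ra=c'(\xi)[M]\;\partial_\alpha Q^\alpha f(\xi)+o(1).
\end{equation}
We work with the chain defining $Q^\alpha$. It carries no added field after time $r^n$ or before time $r^n-T_0$. Apply the first bound of Theorem \ref{t3} on $[t^n-t_*,t^n]$, Lemma \ref{energy} on $[r^n-T_0,t^n-t_*]$, and the second bound of Theorem \ref{t3} before that. For each $\eps>0$ this gives
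\begin{equation}\label{decay}
\|f_t\|_*\le C_\eps e^{-(\lambda-\eps)(t^n-t)},\qquad t\le t^n-t_* .
\end{equation}
Let $W(r):=n^{d/2}\dot P_{t^n}^{\vt^r}f(\xi)$, so that $W(r^n)=\partial_\alpha Q^\alpha f(\xi)$. Fix $\eps_1>0$ with $\eps_1<\min\{\eps_0,\kappa/2\lambda,d/2\lambda\}$. Choose $r_0=\eps_1\log n+O(1)$ with $r^n-r_0\in\bb N$.

Apply Theorem \ref{t4} to the function $f_{r_0+t_*}$, with $T=r_0$, $M_0=n^{-d/2}M$ and the control $-c'(\xi)[M]\vt^{r_0}$. By Lemma \ref{A2}, the initial datum contributes $e^{-\lambda r_0}(c'(\xi)[M]h+O(e^{-\beta r_0}))$ to $m_T$. On the support of the control, $u$ is within $Ce^{-\beta r_0}$ of $\bar u$, so the control cancels the main term. Thus $\|m_T\|_2\le Ce^{-(\lambda+\beta)r_0}$. Since $n^{d/2}e^{-\lambda t^n}$ is constant, \eqref{decay} gives
\[
\big|\la M,DQ^\alpha f(\xi)\ra-c'(\xi)[M]W(r_0)\big|\le C_\eps\big(e^{-\beta r_0}+n^{-\kappa}e^{\lambda r_0}\big)e^{\eps t^n}.
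\]

Now let $r\in\{r_0,r_0+1,\dots,r^n-1\}$. Condition on the configuration at time $r-r_0$. From that time on, apply Theorem \ref{t4} with $T=r_0+1$, $M_0=0$ and the control $\vt^r-\vt^{r+1}$. The two parts cancel exactly for the equation linearized at $\bar u$. Whatever the starting configuration, the true coefficients differ from those by $O(e^{-\beta r_0}+n^{-d/2})$ on the relevant time interval. Therefore
\[
|W(r)-W(r+1)|\le C_\eps\big(e^{-\beta r_0}+n^{-d/2}+n^{-\kappa}\big)e^{\eps t^n}.
\]
There are $O(\log n)$ such terms. In both bounds the bracket is at most a negative power of $n$ that does not depend on $\eps$. Taking $\eps$ small proves \eqref{claim}.

\emph{Step 2.} Fix $\eta,\zeta\in\Omega_n$. For $s\in[0,1]$ let $\xi^s$ have independent coordinates with mean $w^s:=s\eta+(1-s)\zeta$. Put
\[
\alpha(s):=c(\eta)-c(w^s),\qquad \Phi(s):=\E[Q^{\alpha(s)}f(\xi^s)].
\]
Differentiating the product measure and using \eqref{claim},
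\begin{align*}
\Phi'(s)&=\E\big[\la\eta-\zeta,DQ^{\alpha(s)}f(\xi^s)\ra+\alpha'(s)\partial_\alpha Q^{\alpha(s)}f(\xi^s)\big]\\
&=\E\big[(c'(\xi^s)-c'(w^s))[\eta-\zeta]\;\partial_\alpha Q^{\alpha(s)}f(\xi^s)\big]+o(1).
\end{align*}
The difference $\xi^s-w^s$ tends weakly to zero in probability, uniformly in $\eta,\zeta,s$. The map $c'$ is uniformly continuous for the weak topology. With \eqref{lipa} we get $\Phi'=o(1)$. Hence
\[
Q^0f(\eta)=Q^{c(\eta)-c(\zeta)}f(\zeta)+o(1)
\]
uniformly. Finally, average over $\zeta\sim\mu^n$. By Lemma \ref{steady}, $c(\zeta)\to c(\bar u)=0$ in probability, and \eqref{lipa} completes the proof.
\end{proof}

It remains to compare the steady state with its controlled version. In Section \ref{s6} we prove the following bounds.

\begin{theorem}\label{t5}
For each $\alpha\in\bb R$, every limit point of $\|\mu^nQ^\alpha-\mu^n\|_{\TV}$ lies between
\[
\mc G\big(|\alpha|e^{-b}\|h\|_{\mc C}\big)\qquad\text{and}\qquad\mc G\big(|\alpha|e^{-b+2\lambda t_*}I(\vt)^{1/2}\big).
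\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $c$ is weakly continuous, $c(\eta)\to c(u_0)$ in $\nu^n$-probability. By Proposition \ref{p1} and \eqref{lipa},
\[
d_n(t^n;\nu^n)=\|\mu^nQ^{c(u_0)}-\mu^n\|_{\TV}+o(1).
\]
Apply Theorem \ref{t5}. Then let $t_*\downarrow0$ and $I(\vt)\downarrow\|h\|_{\mc C}^2$, as Lemma \ref{A3} allows. This proves the first statement.

Any sequence of configurations has a subsequence converging weakly to a profile. By Lemma \ref{A2}, $c(\mathbf 0)\le c(u_0)\le c(\mathbf 1)$ and $c(\mathbf 1)>0$. The empty and full configurations realize the two extreme profiles, so the second statement follows.
\end{proof}

\section{The tangent process}\label{s4}

We realize the chain with labels. Each site carries a label. The edge $e$ rings at rate $n^2c_e$, even when $\eta_x=\eta_y$, and then its endpoints exchange their occupations and labels. Each $z\in\partial\Lambda_n$ rings at rate $n^2$. Its label is then killed and replaced by a new one, whose occupation is Bernoulli$(\rho_z)$. Let $\widehat L$ be the generator of the pair $(X_t,\eta_t)$, where $X_t$ is the position of a given label. Functions of this pair are set to zero after the label is killed.

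We regard $Df$ as a function of $(z,\eta)$. When $e$ rings, its value at the label sitting at $z$ jumps by
\[
J_e(z):=D_z\nabla_ef(\eta).
\]
A direct check gives
\begin{equation}\label{alg}
\nabla_ef=(\eta_x-\eta_y)J_e(x),\qquad J_e(y)=-J_e(x),\qquad \nabla_ef(\eta^z)=\nabla_ef(\eta)+(1-2\eta_z)J_e(z),
\end{equation}
and $D_yf-D_xf=J_e(x)$ when $\eta_x=\eta_y$. The product rule $D_z(cf)=c\,D_zf+D_zc\cdot f(\eta^z)$ gives
\begin{equation}\label{comm}
D_zLf=\widehat LDf(z,\eta)+q_z,\qquad q_z:=n\sum_eD_zg_e\cdot\nabla_ef(\eta^z).
\end{equation}
Define
\[
\mc R(f):=n^2\sum_{e,z}J_e(z)^2+n^2\sum_{w\in\partial\Lambda_n}\Big((D_wf)^2+\sum_{z\ne w}(D_wD_zf)^2\Big).
\]
If $\widehat\Gamma$ is the carr\'e du champ of $\widehat L$, then $\sum_z\widehat\Gamma Df(z,\eta)$ is comparable to $\mc R(f)$. By \eqref{alg} and the finite range of $g$,
\[
\Gamma f+|q|^2\le C\mc R(f).
\]

\begin{lemma}\label{energy}
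For all $\eta$, $f$ and $t\le T$,
\[
\E_\eta|Df_t(\eta_t)|^2+\int_t^T\E_\eta\big[\mc R(f_s)(\eta_s)\big]ds\le Ce^{C(T-t)}\,\E_\eta|Df(\eta_T)|^2 .
\]
Moreover, for each $p\ge2$,
\begin{equation}\label{conc}
\|f(\eta_T)-P_Tf(\eta)\|_{L^p(\bb P_\eta)}\le C_pe^{CT}\|f\|_* .
\end{equation}
\end{lemma}

\begin{proof}
Exchanges permute the labels and killing removes one term, so $\sum_z\widehat L(Df)^2(z,\eta)\le L|Df|^2$. Since $\partial_tf_t=-Lf_t$, identity \eqref{comm} gives $(\partial_t+\widehat L)Df_t=-q$. Therefore
\[
(\partial_t+L)|Df_t|^2\ge\sum_z\widehat\Gamma Df_t-2\la Df_t,q\ra\ge C^{-1}\mc R(f_t)-C|Df_t|^2 .
\]
Gronwall's inequality proves the first bound.

The martingale $f_t(\eta_t)$ has jumps at most $2\|f_t\|_*\le Ce^{CT}\|f\|_*$. Its bracket $V_t=\int_0^t\Gamma f_s\,ds$ satisfies $\E[V_T-V_t\,|\,\mc F_t]\le K:=Ce^{CT}\|f\|_*^2$ for all $t$. Expanding $V_T^j$ as an iterated integral gives $\E V_T^j\le j!K^j$. The Burkholder--Rosenthal inequality now yields \eqref{conc}.
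\end{proof}

We now define the tangent process. Let $\vt$ be a control, and let $M_0$ be supported on the occupied sites of $\eta$. Let $\mathbf w_e\in\bb R^{\Lambda_n}$ be the indicator of the occupied endpoint of $e$ if $\eta_x\ne\eta_y$, and zero otherwise. By \eqref{alg}, $\nabla_ef=\la\mathbf w_e,J_e\ra$. For $M$ supported on occupied sites, put
\[
a_e:=\frac1{nc_e}\Big[\Big(\sum_zM_zD_zg_e+\tfrac12n^{-d/2}\vt_e(\eta_x-\eta_y)\Big)\mathbf w_e-\sum_zM_zD_zg_e\,\mathbf 1_z\Big].
\]
This vector is again supported on occupied sites. It satisfies
\begin{equation}\label{ae}
\sum_en^2c_e\la a_e,J_e\ra=\la M,q\ra+L^\vt f,\qquad \sum_en^2|a_e|^2\le C\big(|M|^2+\|\vt\|_\infty^2\big).
\end{equation}
The \emph{tangent process} $M_t$ evolves by three rules:
\begin{itemize}
\item when $e$ rings, we add $a_e$ to $M$ and then exchange the coordinates $x$ and $y$;
\item when $z\in\partial\Lambda_n$ rings, we set $M_z=0$;
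\item between rings, $\frac d{dt}M=-\sum_en^2c_ea_e$.
\end{itemize}
So the weight carried by each particle is a martingale until its label is killed. Let $\mc L$ be the generator of $(M_t,\eta_t)$.

\begin{lemma}\label{tangent}
For every $f$,
\begin{equation}\label{inter}
\mc L\la M,Df\ra=\la M,DLf\ra+L^\vt f .
\end{equation}
Consequently, if $\vt$ is supported in $[0,t]$ and $t\le T$,
\begin{equation}\label{bismut}
\la M_0,DP_Tf(\eta)\ra+\dot P^\vt_Tf(\eta)=\E_\eta\la M_t,Df_t(\eta_t)\ra .
\end{equation}
Also, $\E|M_t|^4\le Ce^{Ct}(|M_0|+\|\vt\|_\infty)^4$.
\end{lemma}

\begin{proof}
The edge $e$ contributes to $\mc L\la M,Df\ra$ the term
\[
n^2c_e\big[\la M+a_e,Df+J_e\ra-\la M,Df\ra-\la a_e,Df\ra\big]=n^2c_e\big[\la M,J_e\ra+\la a_e,J_e\ra\big].
\]
The terms $\la M,J_e\ra$ and the boundary rings add up to $\la M,\widehat LDf\ra$. Now \eqref{ae} and \eqref{comm} give \eqref{inter}. Dynkin's formula for $\la M_t,Df_t\ra$ gives \eqref{bismut}.

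Exchanges preserve $|M|$, killing decreases it, and the increments $a_e$ are compensated. Hence \eqref{ae} gives $\mc L|M|^4\le C(|M|^4+\|\vt\|_\infty^4)$, which proves the moment bound.
\end{proof}

The last result of this section is the regularity of $Df_t$ on occupied sites. Let $\Delta_n$ be the discrete Laplacian on $\Lambda_n$, with the factor $n^2$ and zero boundary values. Put
\[
\|\phi\|_{H^{\pm1}}^2:=\la\phi,(-\Delta_n)^{\pm1}\phi\ra.
\]
Call a configuration \emph{$k$-dense} if every cube of side $k$ in $\Lambda_n$ contains a particle. If $\eta_t$ is $k$-dense, let $\psi_t(z)$ be the value of $Df_t(\eta_t)$ at an occupied site nearest to $z$. Otherwise let $\psi_t=0$.

\begin{lemma}\label{H1}
There is $q_0=q_0(d)$ such that, for $k^{q_0}\le n$,
\[
\int_0^{T-k^2/n^2}\E_\eta\|\psi_t\|_{H^1}^2\,dt\le Ck^{q_0}e^{CT}\|f\|_*^2 .
\]
\end{lemma}

\begin{proof}
Fix $s$, put $s':=s+k^2/n^2$, and condition on $\eta_s$. For $t\in[s,s']$ let $\Psi^z_t$ be the value of $Df_t$ at the label that was at $z$ at time $s$. By \eqref{comm}, it is a martingale minus the time integral of $q$ along that label. Distinct labels occupy distinct sites, so Doob's inequality gives
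\[
\sum_z\E\big[(\Theta^z)^2\big]\le C\bar{\mc R},\qquad \Theta^z:=\sup_{s\le t\le s'}|\Psi^z_t-\Psi^z_s|,\qquad \bar{\mc R}:=\int_s^{s'}\E\big[\mc R(f_t)\big]dt .
\]

Consider two occupied sites $z,z'$ at distance $O(k)$. When $g=0$, their labels perform independent killed random walks until they become adjacent. Two such walks are alive and at a common site at time $(s+s')/2$ with probability at least $C^{-1}k^{-p}$, where $p=p(d)$. Once adjacent, the labels stay alive and adjacent for a time $n^{-2}/2$ with probability bounded below. The perturbation $g$ affects the motion of the two labels with probability $O(k^2/n)$, which is negligible if $q_0>p+2$. So the expected time during which they are alive and adjacent is at least $C^{-1}k^{-p}n^{-2}$.

When they sit on an edge $e$, both endpoints are occupied, and therefore
\[
|\Psi^z_s-\Psi^{z'}_s|\le\Theta^z+\Theta^{z'}+|J_e(x)|.
\]
Square, integrate over the time spent adjacent, take expectations and sum over the pairs. This gives
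\[
\sum_{z,z'}(\Psi_s^z-\Psi_s^{z'})^2\le Ck^{p+d+2}\bar{\mc R}.
\]
A label within distance $O(k)$ of $\partial\Lambda_n$ is killed before time $s'$ with probability bounded below. For these labels, $\sum_z(\Psi^z_s)^2\le C\bar{\mc R}$.

Each nonzero term of $\|\psi_s\|_{H^1}^2$ is $n^2$ times a term in one of these two sums, and each term is used $O(k^d)$ times. Hence $\|\psi_s\|_{H^1}^2\le Ck^{p+2d+2}n^2\bar{\mc R}$. Integrate in $s$ and apply Lemma \ref{energy}.
\end{proof}

\section{The linear response estimate}\label{s5}

In this section we prove Theorem \ref{t4}. We need hydrodynamic limits with a polynomial rate, first for the density and then for the tangent process.

The letter $\kappa$ denotes a positive exponent that depends only on $d$ and may decrease from line to line. All times are $O(\eps_0\log n)$. The constant $\eps_0$ is chosen last, so small that the factors $e^{CT}$ are absorbed by the powers $n^{-\kappa}$. An event is \emph{overwhelming} if its complement has probability $O(n^{-K})$ for every $K$. By \eqref{conc} and a union bound, for fixed $\theta>0$ and $\eps_0$ small, the following event is overwhelming at each time $t$:
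\begin{equation}\label{cubes}
\text{every average of $\eta_t$ over a cube of side $k=\lfloor n^\theta\rfloor$ is within $k^{-1/4}$ of its mean.}
\end{equation}
We use this for only two values of $\theta$. The first gives the scales
\[
\ell:=\lfloor n^{1/(20d+20)}\rfloor,\qquad \sigma:=\ell^{12}/n^2 .
\]
Sites and edges at distance at least $2\ell^{13}$ from $\partial\Lambda_n$ are called \emph{interior}.

\begin{lemma}\label{loc}
Let $z$ be interior. Suppose that all averages of $\xi\in\Omega_n$ over cubes of side $\ell$ within distance $\ell^{13}$ of $z$ are within $\delta$ of $r\in[0,1]$. Then, for every local function $\varphi$,
\[
\big|\E_\xi\varphi(\tau_z\eta_\sigma)-\nu_r(\varphi)\big|\le C_\varphi(\delta+\ell^{-1}).
\]
If $\varphi$ does not depend on the coordinate $0$, the same bound holds with $\tau_z$ replaced by $\tau_{X_\sigma}$, where $X$ is the label started at $z$.
\end{lemma}

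\begin{proof}
Within distance $\ell^{13}$ of $z$ and up to time $\sigma$, the rings can be coupled with those of the stirring process on $\bb Z^d$, except with probability $O(\ell^{13d+12}/n)$. The labels that matter stay in this region with overwhelming probability. So we may take $g=0$ and work on $\bb Z^d$.

It suffices to treat $\varphi=\prod_{j\in S}\xi_j$. Follow the labels backwards in time. By translation invariance, the two expectations are
\[
\E\prod_{j\in S}\xi(z+Z^j_\sigma)\qquad\text{and}\qquad\E\prod_{j\in S}\xi(z+Z^j_\sigma-Z^0_\sigma),
\]
where the $Z^j$ are stirring paths started at $j$, and $0\notin S$ in the second case.

The difference of two such paths is a symmetric random walk on $\bb Z^d\setminus\{0\}$. By Nash's inequality, its transition probabilities are $O((n^2t)^{-d/2})$. Hence at time $\sigma-\ell^4/n^2$ all mutual distances exceed $\ell^5$, except with probability $O(\ell^{-1})$. In the remaining time the paths then move as independent walks, up to a negligible error. The law of each of these walks is within $O(\ell^{-1})$, in total variation, of its convolution with the uniform law on a cube of side $\ell$. So each factor averages to $r+O(\delta+\ell^{-1})$.
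\end{proof}

For $\phi\in\bb R^{\Lambda_n}$ put $\nabla_e^n\phi:=n(\phi_y-\phi_x)$, and let $B_e:=g_e(\eta_x-\eta_y)$. Then
\begin{equation}\label{linear}
L\la\phi,\eta\ra=\la\Delta_n\phi,\eta\ra+n^2\sum_{z\in\partial\Lambda_n}\rho_z\phi_z+\sum_eB_e\nabla_e^n\phi .
\end{equation}

\begin{lemma}\label{lln}
Let $u$ solve \eqref{hydro} with $u_0=\eta$. For $n^{-\kappa}\le t\le2\eps_0\log n$,
\[
\max_z|\E_\eta\eta_t(z)-u_t(z/n)|\le Cn^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Put $u^n_t(z):=\E_\eta\eta_t(z)$. Let $p_t$ be the kernel of $e^{t\Delta_n}$, and let $H^n_t$ be the discrete heat flow with boundary values $\rho$. By \eqref{linear},
\begin{equation}\label{duh}
u^n_t(z)=H^n_{t-s}u^n_s(z)+\int_s^t\sum_e\nabla^n_ep_{t-r}(z,\cdot)\,\E_\eta B_e(\eta_r)\,dr .
\end{equation}
The kernel $p_t$ is a product of one-dimensional kernels. The usual bounds on these give $\sum_e|\nabla_e^np_t(z,\cdot)|\le Ct^{-1/2}$. The same sum over non-interior edges is at most $C\ell^{13}/(nt)$. So the integral in \eqref{duh} is $O(\sqrt{t-s})$, and non-interior edges contribute $O(n^{-\kappa})$ to it.

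Take $t-s=\ell^{13}/n$. Since $H^n_{t-s}u^n_s$ has gradient $O((t-s)^{-1/2})$, the function $u^n_t$ varies by $O((\ell^{13}/n)^{1/2})$ over distances $\ell^{13}$. Now use \eqref{cubes} at time $t-\sigma$, and apply Lemma \ref{loc} to $B_e$ and to $\varphi=\xi_0$. For interior edges and $t\ge2\ell^{13}/n$ this gives
\[
\E_\eta B_e(\eta_t)=F_i(x/n,u^n_t(x))+O(\ell^{-1/4}).
\]

Let $t_0$ be a small negative power of $n$. At time $t_0$, both $u^n$ and $u$ are within $C\sqrt{t_0}$ of the corresponding heat flows started from $\eta$. By Fourier expansion, these two flows differ by $O(n^{-1}t_0^{-C})$. After time $t_0$, Lemma \ref{A1} shows that $u_t(\cdot/n)$ satisfies \eqref{duh} with $F_i(x/n,u_r(x/n))$ in place of $\E_\eta B_e$, up to $O(n^{-1}t_0^{-C}+n^{-\kappa})$. Since $F$ is Lipschitz, Gronwall's inequality with kernel $(t-r)^{-1/2}$ concludes the proof.
\end{proof}

\begin{lemma}\label{tlln}
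Let $M$ be the tangent process, let $m$ solve \eqref{lin}, and suppose that $|M_0|+\|\vt\|_{C^1}\le1$. Let $\phi\in C^1(\overline{\bb D})$ vanish on $\partial\bb D$. For $t\le2\eps_0\log n$,
\[
\Big\|n^{-d/2}\la M_t,\phi(\cdot/n)\ra-\int m_t\phi\Big\|_{L^2(\bb P_\eta)}\le Cn^{-\kappa}\|\phi\|_{C^1}.
\]
In particular, if $m_t=0$ then $\E_\eta\|M_t\|_{H^{-1}}^2\le Cn^{-\kappa}$.
\end{lemma}

\begin{proof}
Let $\phi_s$ be any time-dependent Lipschitz function vanishing on $\partial\bb D$. By \eqref{inter} and \eqref{linear}, the process $n^{-d/2}\la M_s,\phi_s\ra$ has drift
\begin{equation}\label{drift}
n^{-d/2}\sum_zM_s(z)\Big((\partial_s+\Delta_n)\phi_s(z)+\sum_eD_zB_e\nabla^n_e\phi_s\Big)+\tfrac12n^{-d}\sum_e\vt_e(\eta_x-\eta_y)^2\nabla_e^n\phi_s .
\end{equation}
By \eqref{ae}, its martingale part has variance at most $Ce^{Ct}n^{-d}\sup_s\|\phi_s\|_{\rm Lip}^2$.

\emph{Short intervals.} Let $t_0$ be a small negative power of $n$. Take $\phi_s=e^{(s'-s)\Delta_n}\phi$ on $[s'-t_0,s']$. This flow does not increase the Lipschitz constant, and it moves $\phi$ by $O(\sqrt{t_0}\|\phi\|_{\rm Lip})$. Hence
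\begin{equation}\label{short}
\big\|n^{-d/2}\la M_{s'}-M_{s'-t_0},\phi\ra\big\|_{L^2(\bb P_\eta)}\le Ce^{Ct}\big(\sqrt{t_0}+n^{-d/2}\big)\|\phi\|_{\rm Lip}.
\end{equation}
The same bound holds over shorter intervals.

\emph{The dual equation.} Let $\|\phi\|_{C^1}=1$. From now on, let $\phi_s$ solve
\[
\partial_s\phi_s+\Delta\phi_s+F'(v,u_s)\cdot\nabla\phi_s=0,\qquad\phi_t=\phi,
\]
with zero boundary values. Then
\[
\int m_t\phi=\int m_0\phi_0+\int_0^t\!\!\int\chi(u_s)\,\vt\cdot\nabla\phi_s .
\]
By Lemma \ref{A1} and \eqref{short}, the intervals $[0,t_0]$ and $[t-t_0,t]$ contribute only an error $O(n^{-\kappa})$. On the interval between them, $u$ and $\phi_s$ are smooth, with norms at most $Ce^{Ct}t_0^{-C}$. We choose the exponent of $t_0$ so small that these factors are absorbed by the powers $n^{-\kappa}$ obtained so far.

By \eqref{conc}, \eqref{cubes} and Lemmas \ref{loc} and \ref{lln}, the last term of \eqref{drift} is within $O(n^{-\kappa})$ of $\int\chi(u_s)\vt\cdot\nabla\phi_s$ in $L^2(\bb P_\eta)$. Up to a similar error, the first term is
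\begin{equation}\label{omega}
Z_s:=n^{-d/2}\la M_s,\omega_s(\cdot,\eta_s)\ra,\qquad \omega_s(z,\eta):=\sum_eD_zB_e\nabla_e^n\phi_s-(F'(v,u_s)\cdot\nabla\phi_s)(z/n).
\end{equation}
It remains to bound $\int Z_s\,ds$.

\emph{Replacement.} The function $\omega_s(z,\cdot)$ is local around $z$ and does not depend on $\eta_z$. Recall that $\frac d{dr}\nu_r(\varphi)=\sum_z\nu_r(D_z\varphi)$ for local $\varphi$. Hence, for interior $z$, its mean under $\nu_{u_s(z/n)}$ is $O(n^{-\kappa})$.

Let $\widetilde M_s$ be obtained by transporting $M_{s-\sigma}$ with the labels, without changing the weights. By \eqref{ae}, $\E|M_s-\widetilde M_s|^2\le Ce^{Ct}\sigma$. On an overwhelming event, the averages of $\eta_{s-\sigma}$ over cubes of side $\ell$ are within $O(n^{-\kappa})$ of $u_s$. On this event, the second part of Lemma \ref{loc} applies to each interior label. The other labels are a fraction $O(\ell^{13}/n)$ of the total, and we bound their contribution by Cauchy--Schwarz. Off this event we use the fourth moment of $|M|$. Altogether,
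\[
\|\E[Z_s\,|\,\mc F_{s-\sigma}]\|_{L^2}\le Cn^{-\kappa}.
\]
The variables $Z_s-\E[Z_s\,|\,\mc F_{s-\sigma}]$ are uncorrelated at lags larger than $\sigma$. Their time integral therefore has second moment $O(n^{-\kappa})$. This proves the first statement.

The eigenfunctions of $\Delta_n$ are restrictions of Dirichlet eigenfunctions of $\bb D$. The one with wave number $j$ has $C^1$ norm $O(|j|)$ and eigenvalue of order $-|j|^2$. If $m_t=0$, we use the first statement for $|j|\le R$ and Parseval's identity for the other modes. This gives
\[
\E\|M_t\|_{H^{-1}}^2\le CR^dn^{-2\kappa}+CR^{-2}e^{Ct}.
\]
Take $R$ to be a small power of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Suppose first that $M_0$ is supported on occupied sites. By Lemma \ref{A3}, there is a control $\vt'$ supported in $[T+t_*/4,T+t_*/2]$ that brings $m_T$ to zero. It depends linearly on $m_T$, and $\|\vt'\|_{C^1}\le C\|m_T\|_2$. Run the tangent process with the control $\vt+\vt'$. We may normalize so that $|M_0|+\|\vt\|_{C^1}=1$; then $\|\vt'\|_{C^1}\le Ce^{CT}$.

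Let $t\in[T+t_*/2,T+3t_*/4]$. By Lemma \ref{tlln}, $\E\|M_t\|_{H^{-1}}^2\le Cn^{-\kappa}$. Choose $k=\lfloor n^\theta\rfloor$ with $\theta$ so small that $k^{q_0}\le n^{\kappa/2}$. By Lemma \ref{A1}, $u_t$ is bounded below by a positive constant depending on $t_*$. So Lemma \ref{lln} and \eqref{cubes} show that $\eta_t$ is $k$-dense with overwhelming probability. On that event, since $M_t$ vanishes on empty sites,
\[
|\la M_t,Df_t(\eta_t)\ra|=|\la M_t,\psi_t\ra|\le\|M_t\|_{H^{-1}}\|\psi_t\|_{H^1}.
\]
The complementary event contributes a negligible amount, by Lemmas \ref{energy} and \ref{tangent}. Average \eqref{bismut} over $t$ and apply Lemma \ref{H1}. After decreasing $\kappa$, we obtain
\begin{equation}\label{onecol}
\big|\la M_0,DP_{T+t_*}f(\eta)\ra+\dot P_{T+t_*}^{\vt+\vt'}f(\eta)\big|\le Cn^{-\kappa}\big(|M_0|+\|\vt\|_{C^1}\big)\|f\|_* .
\end{equation}

Our class of models is invariant under the exchange of particles and holes. Hence \eqref{onecol} also holds for $M_0$ supported on empty sites. Both terms on its left are linear in $(M_0,\vt)$, and so is $\vt'$. Splitting $M_0$ into its two parts therefore proves \eqref{onecol} in general. Finally, \eqref{CR} and \eqref{conc} give
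\[
|\dot P^{\vt'}_{T+t_*}f|\le C\|m_T\|_2\min\{\|f\|_\infty,\|f\|_*\}.\qedhere
\]
\end{proof}

\section{Total variation distance between controlled steady states}\label{s6}

In this section we prove Theorems \ref{t2} and \ref{t5}. The rates are again independent of time.

\begin{lemma}\label{steady}
With overwhelming $\mu^n$-probability, all averages of $\eta$ over cubes of side $\ell$ are within $O(n^{-\kappa_1})$ of $\bar u$, for some $\kappa_1>0$. Moreover,
\[
\Var_{\mu^n}(f)\le C\|f\|_*^2.
\]
If $\|f^n\|_*$ is bounded and $\mu^n(|Df^n|^2)\to0$, then $\Var_{\mu^n}(f^n)\to0$.
\end{lemma}

\begin{proof}
For the first claim, run the stationary chain for a time $\eps_0\log n$, and use Lemma \ref{lln}, \eqref{cubes} and Lemma \ref{A2}. For the others, Lemma \ref{energy} gives
\[
\Var_{\mu^n}(f)=\sum_{j\ge0}\mu^n\big(P_1(P_jf)^2-(P_{j+1}f)^2\big)\le C\sum_{j\ge0}\mu^n(|DP_jf|^2).
\]
The $j$-th term is at most $Ce^{-\lambda j}\|f\|_*^2$ by Theorem \ref{t3}, and at most $Ce^{Cj}\mu^n(|Df|^2)$ by Lemma \ref{energy}.
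\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By Lemma \ref{steady}, $\Var Y(\phi)\le Cn^{-d}\sum_z\phi(z/n)^2$. The form $\mc C$ is bounded on $L^2$. So we may assume that $\phi$ belongs to the range of $e^{sA^*}$ for some $s>0$. Then $\phi_t:=e^{-tA^*}\phi$ is smooth for $t\le0$ and vanishes on $\partial\bb D$.

Consider the stationary chain on $[-T,0]$. By Dynkin's formula,
\begin{equation}\label{dyn}
Y(\phi)(\eta_0)=Y(\phi_{-T})(\eta_{-T})+\mc M^\phi+\int_{-T}^0R_t(\eta_t)\,dt,\qquad R_t:=(\partial_t+L)Y(\phi_t),
\end{equation}
where $\mc M^\phi$ is the terminal value of a martingale and $\mu^n(R_t)=0$.

By \eqref{linear}, $D_zR_t=n^{-d/2}(\omega_t(z,\eta)+O(1/n))$, with $\omega_t$ defined by \eqref{omega} for $u=\bar u$. In particular, $\|R_t\|_*\le C$. By \eqref{comm} and Lemma \ref{energy}, the vector $DP_\sigma R_t(\xi)$ is within $O(\sqrt\sigma)$, in Euclidean norm, of the vector whose $z$-th entry is $\E_\xi[D_{X_\sigma}R_t(\eta_\sigma)]$. Here $X$ is the label started at $z$. Lemmas \ref{loc} and \ref{steady} then give $\mu^n(|DP_\sigma R_t|^2)\to0$, and so $\Var_{\mu^n}(P_\sigma R_t)\to0$. Since $P_s$ contracts variances, the covariance of $R_t(\eta_t)$ and $R_{t'}(\eta_{t'})$ tends to zero for $t\ne t'$. These covariances are bounded, so the integral in \eqref{dyn} tends to zero in $L^2$.

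The martingale has jumps $O(n^{-1-d/2})$. By Lemmas \ref{loc} and \ref{steady}, its bracket converges in probability to
\[
2\int_{-T}^0\int\chi(\bar u)|\nabla\phi_t|^2.
\]
The boundary rings contribute $O(1/n)$ to it. The martingale central limit theorem therefore applies. The first term on the right of \eqref{dyn} has variance at most $C\|\phi_{-T}\|_\infty^2$. Let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
Shift time so that $t^n$ becomes $0$, and take $T>T_0+2t_*$. Put $a:=\alpha e^{-b+2\lambda t_*}$ and $\tilde\vt_t:=\vt_{t+2t_*}$. Then $\mu^nQ^\alpha$ is the law at time $0$ of the chain started from $\mu^n$ at time $-T$, with the added field $an^{-d/2}\tilde\vt$. This field multiplies the rate of $e$ by $1+\delta_e$, where
\[
\delta_e:=\frac{a\,\tilde\vt_e(\eta_x-\eta_y)}{2c_e\,n^{1+d/2}} .
\]
Let $\mc M$ be the compensated sum of the $\delta_e$ over all rings. By Girsanov's formula and Taylor expansion, the density $\mc Z$ of the controlled path law with respect to the stationary one satisfies
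\[
\log\mc Z=\mc M-\tfrac12\la\mc M\ra+o(1)
\]
in probability. As in the previous proof, the brackets converge:
\[
\la\mc M\ra\to a^2I(\vt),\qquad \la\mc M,\mc M^\phi\ra\to a\iint\chi(\bar u)\,\tilde\vt_t\cdot\nabla\phi_t=\alpha e^{-b}\int h\phi .
\]
The last equality holds because $\vt$ creates $h$ and $e^{2t_*A}h=e^{-2\lambda t_*}h$. By \eqref{dyn} and the martingale central limit theorem, $(\log\mc Z,Y(\phi))$ is asymptotically Gaussian, with this covariance.

The limit of $\mc Z$ has mean one, so the variables $\mc Z$ are uniformly integrable. Therefore
\[
\|\mu^nQ^\alpha-\mu^n\|_{\TV}\le\tfrac12\E|\mc Z-1|\longrightarrow\mc G\big(|a|I(\vt)^{1/2}\big).
\]
This is the upper bound.

Uniform integrability also allows us to tilt the Gaussian limit by $\mc Z$; this is Le Cam's third lemma. It shows that, under $\mu^nQ^\alpha$, the variable $Y(\phi)$ converges in law to $\mc N(\alpha e^{-b}\int h\phi,\mc C(\phi))$. Total variation is lower semicontinuous under weak convergence. Every limit point is thus at least $\mc G(|\alpha|e^{-b}\,|\!\int h\phi|/\sqrt{\mc C(\phi)})$. The admissible $\phi$ are dense in $L^2$, and the supremum over them gives the lower bound.
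\end{proof}

\appendix

\section{Estimates on the hydrodynamic equation}

Note that $F(v,0)=F(v,1)=0$. The first lemma consists of standard parabolic estimates \cite{LSU}. It allows $F$ to depend smoothly on time.

\begin{lemma}\label{A1}
For every profile $u_0$, equation \eqref{hydro} has a unique mild solution with values in $[0,1]$, and it obeys the comparison principle. The following bounds are uniform in $u_0$.
\begin{itemize}
\item[(i)] The solution $u_t$ is within $C\sqrt t$ of the heat flow of $u_0$ with boundary values $\rho$.
\item[(ii)] For $t\ge t_0$, with $t_0\le1$, each derivative of $u$ is bounded by $Ct_0^{-C}$.
\item[(iii)] For each $s>0$ there is $\delta>0$ such that $\delta\le u_t\le1-\delta$ for $t\ge s$.
\item[(iv)] Solutions of \eqref{lin} satisfy $\|m_t\|_2\le Ce^{Ct}(\|m_0\|_2+\|\vt\|_\infty)$. When $\vt=0$, each derivative of $m$ at time $t+s$ is at most $C_s\|m_t\|_2$.
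\item[(v)] The solution of the dual equation in Lemma \ref{tlln} is Lipschitz in space and $\frac12$-H\"older in time, with constant $Ce^{Ct}\|\phi\|_{C^1}$. On $[t_0,t-t_0]$ each of its derivatives is at most $Ce^{Ct}t_0^{-C}\|\phi\|_{C^1}$.
\end{itemize}
\end{lemma}

\begin{proof}
The flux and $F'$ are bounded. Duhamel's formula and the gradient bound for the Dirichlet heat kernel give existence, uniqueness, (i) and the first part of (v). The energy inequality gives the first part of (iv). The derivative bounds follow from Schauder estimates away from the initial time. For (iii), note that $u$ and $1-u$ solve linear parabolic equations with bounded coefficients and positive boundary values, and compare them with a barrier.
\end{proof}

Let $S_t$ be the solution operator of \eqref{lin} with $\vt=0$, along the solution started from $u_0$.

\begin{lemma}\label{A2}
Equation \eqref{hydro} has a unique stationary profile $\bar u$, and $A$ has a simple principal eigenvalue $-\lambda<0$ with eigenfunction $h>0$. There are $\beta>0$ and bounded linear forms $c'(u_0)$ on $L^2$ such that, uniformly in $u_0$,
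\[
\|u_t-\bar u\|_\infty\le Ce^{-\beta t},\qquad \big\|e^{\lambda t}S_tm-c'(u_0)[m]\,h\big\|_2\le Ce^{-\beta t}\|m\|_2 .
\]
Moreover, $e^{\lambda t}(u_t-\bar u)\to c(u_0)h$, and $c'$ is the derivative of $c$ along segments. The maps $c$ and $c':\{\text{profiles}\}\to(L^2)^*$ are uniformly continuous for the weak topology on profiles. The map $c$ is nondecreasing, and $c(\mathbf 1)>c(\bar u)=0$.
\end{lemma}

\begin{proof}
The difference of two solutions satisfies $\partial_tw=\Delta w-\dv(\mathbf bw)$, with $\mathbf b$ bounded and zero boundary values. This is the forward equation of a diffusion with bounded drift, killed on $\partial\bb D$. In each unit of time it is killed with probability bounded below. So $\|w_t\|_1$ decays exponentially, and by Lemma \ref{A1} so does $\|w_t\|_\infty$. This gives $\bar u$ and the first bound.

The same argument shows that $e^{tA}$ decays exponentially. By the Krein--Rutman theorem, $A$ has a simple eigenvalue $-\lambda<0$ with positive right and left eigenfunctions $h$ and $h^*$, which we normalize by $\int hh^*=1$. The rest of the spectrum lies to the left of $-\lambda$, at a positive distance. Write
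\[
S_t=e^{tA}-\int_0^te^{(t-s)A}\dv\big[(F'(v,u_s)-F'(v,\bar u))S_s\big]ds .
\]
On $L^2$ we have $\|e^{rA}\dv\|\le C(1+r^{-1/2})e^{-\lambda r}$, and the difference of the coefficients decays exponentially in $s$. Gronwall's inequality gives $\|S_t\|\le Ce^{-\lambda t}$. Now split the formula according to the spectral projection on $h$. After decreasing $\beta$, this gives the second bound, with
\[
c'(u_0)[m]=\lim_{t\to\infty}e^{\lambda t}\int h^*S_tm.
\]

The operator $S_t$ is the derivative of the map $u_0\mapsto u_t$. Integrating along the segment from $\bar u$ to $u_0$ gives the statements about $c$. By Lemma \ref{A1}(i) at small times and Gronwall's inequality afterwards, the map $u_0\mapsto u_t$ is continuous from the weak to the uniform topology for each $t>0$. Hence $u_0\mapsto S_t$ is continuous in operator norm. The limits defining $c$ and $c'$ are uniform, and the set of profiles is weakly compact, so both maps are uniformly continuous. Finally, $S_t$ preserves positivity and $c'(\bar u)[m]=\int h^*m$. This gives the last two claims.
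\end{proof}

\begin{lemma}\label{A3}
\begin{itemize}
\item[(i)] Given $m_T\in L^2$ and $t_*\in(0,1]$, there is a control $\vt'$ supported in $[T+t_*/4,T+t_*/2]$ that brings the solution of \eqref{lin} to zero. It is linear in $m_T$, and $\|\vt'\|_{C^1}\le C(t_*)\|m_T\|_2$.
\item[(ii)] The infimum of $I(\vt)$ over the controls that create $h$ equals $\|h\|_{\mc C}^2$, and $0<\|h\|_{\mc C}<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\tilde m_t$ be the uncontrolled solution started from $m_T$ at time $T$. Let $\theta(t)$ decrease smoothly from $1$ to $0$ in the given interval. Then $\theta\tilde m$ solves \eqref{lin} with the control
\[
\vt'_t(v):=-\frac{\theta'(t)}{\chi(u_t(v))}\Big(\int_0^{v_1}\tilde m_t(s,v_2,\dots,v_d)\,ds\Big)\mathbf e_1 .
\]
The bound follows from Lemma \ref{A1}. The same construction works along $\bar u$.

(ii) Consider the Hilbert space of vector fields on $(-\infty,0)\times\bb D$ with squared norm $I$. Let $R\vt\in L^2(\bb D)$ be the state produced by $\vt$ at time $0$, that is,
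\[
\int\phi\,R\vt=\iint\chi(\bar u)\,\vt_t\cdot\nabla e^{-tA^*}\phi .
\]
The form $\mc C$ is bounded on $L^2$, by the energy inequality and exponential decay. So $R$ is bounded, with $(R^*\phi)_t=2\nabla e^{-tA^*}\phi$ and $I(R^*\phi)=\mc C(\phi)$. The construction in (i), applied to $e^{-\lambda t}h$ with $\theta$ increasing from $0$ to $1$, shows that $h$ is in the range of $R$. By Hilbert space duality, the minimum of $I$ over $\{R\vt=h\}$ equals $\|h\|_{\mc C}^2$. This number is therefore positive and finite.

Let $\vt^*$ be the minimizer, and let $s>0$. The field $e^{\lambda s}\vt^*_{\cdot+s}$ produces $e^{\lambda s}h$ at time $-s$, at cost $e^{2\lambda s}\|h\|_{\mc C}^2$. Approximate it by a smooth control with compact support in $(-\infty,-s)$. The resulting error in the state at time $-s$ is as small as we like in $L^2$. By (i), it can be removed during $(-s,0)$ at an arbitrarily small cost. The corrected control creates $h$. Let $s\downarrow0$.
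\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} D.~Aldous and P.~Diaconis. Shuffling cards and stopping times. \emph{Amer. Math. Monthly} 93, 1986.
\bibitem{BE} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, 1985.
\bibitem{MFT} L.~Bertini, A.~De~Sole, D.~Gabrielli, G.~Jona-Lasinio and C.~Landim. Macroscopic fluctuation theory. \emph{Rev. Mod. Phys.} 87, 2015.
\bibitem{Bis} J.-M. Bismut. \emph{Large Deviations and the Malliavin Calculus}. Birkh\"auser, 1984.
\bibitem{Chen1} J.~P. Chen. The cutoff profile for exclusion processes in any dimension. arXiv:2106.03685.
\bibitem{Chen2} J.~P. Chen. Canonical local equilibrium and cutoff profiles for the symmetric exclusion process on discrete tori. arXiv:2609.10304.
\bibitem{DP} A.~De~Masi and E.~Presutti. \emph{Mathematical Methods for Hydrodynamic Limits}. Springer, 1991.
\bibitem{DELO} B.~Derrida, C.~Enaud, C.~Landim and S.~Olla. Fluctuations in the weakly asymmetric exclusion process with open boundary conditions. \emph{J. Stat. Phys.} 118, 2005.
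\bibitem{EL} K.~D. Elworthy and X.-M. Li. Formulae for the derivatives of heat semigroups. \emph{J. Funct. Anal.} 125, 1994.
\bibitem{GNS} N.~Gantert, E.~Nestoridi and D.~Schmid. Mixing times for the simple exclusion process with open boundaries. \emph{Ann. Appl. Probab.} 33, 2023.
\bibitem{GJMM} P.~Gon\c calves, M.~Jara, R.~Marinho and O.~Menezes. Sharp convergence to equilibrium for the SSEP with reservoirs. arXiv:2110.06353.
\bibitem{GLM} P.~Gon\c calves, C.~Landim and A.~Milan\'es. Nonequilibrium fluctuations of one-dimensional boundary driven weakly asymmetric exclusion processes. \emph{Ann. Appl. Probab.} 27, 2017.
\bibitem{HM} M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164, 2006.
\bibitem{HKS} J.~Hermon, G.~Kozma and J.~Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.
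\bibitem{JM} M.~Jara and O.~Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\bibitem{LL} C.~Labb\'e and H.~Lacoin. Mixing time and cutoff for the weakly asymmetric simple exclusion process. \emph{Ann. Appl. Probab.} 30, 2020.
\bibitem{Lac} H.~Lacoin. The cutoff profile for the simple exclusion process on the circle. \emph{Ann. Probab.} 44, 2016.
\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva. \emph{Linear and Quasilinear Equations of Parabolic Type}. Amer. Math. Soc., 1968.
\bibitem{LMO} C.~Landim, A.~Milan\'es and S.~Olla. Stationary and nonequilibrium fluctuations in boundary driven exclusion processes. \emph{Markov Process. Related Fields} 14, 2008.
\bibitem{LS} C.~Landim and S.~Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.
\bibitem{Sal} J.~Salez. Universality of cutoff for exclusion with reservoirs. \emph{Ann. Probab.} 51, 2023.
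\bibitem{SS} L.~J. Schulman and A.~Sinclair. Mixing times and spectra of non-equilibrium symmetric exclusion processes on general graphs. arXiv:2607.22991.
\bibitem{Spohn} H.~Spohn. Long range correlations for stochastic lattice gases in a non-equilibrium steady state. \emph{J. Phys. A} 16, 1983.
\bibitem{Tran} H.-Q. Tran. Cutoff for the non reversible SSEP with reservoirs. \emph{Electron. J. Probab.} 28, 2023.
\end{thebibliography}

\end{document}
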